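\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathsf{C}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\Z}{\mathsf{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ot}{\otimes}
\newcommand{\Sy}{\mathfrak{S}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rank}

\swapnumbers
\theoremstyle{definition}
\newtheorem{para}{}[section]
\theoremstyle{plain}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{theorem}[para]{Theorem}

\title{The Hilton--Eckmann argument and the growth of cohomology\\ in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the dimensions of the extension groups of a finite tensor category
grow subexponentially, whatever the characteristic of the ground field. In
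particular, no finite-dimensional Hopf algebra has cohomology of exponential
growth. As a consequence, Webb's theorem on Auslander--Reiten components holds for
all finite tensor categories, with no finiteness hypothesis on their cohomology.
\end{abstract}

\section*{Introduction}

The argument of B.~Eckmann and P.~J.~Hilton~\cite{EH}, in the graded form given to
it by M.~Su\'arez-\'Alvarez~\cite{SA}, explains why the algebra
$\Ext^\bullet_\C(\one,\one)$ of self-extensions of the unit of a tensor
category~$\C$ is graded-commutative. It does not say how large this algebra is.

P.~Etingof and V.~Ostrik~\cite{EO} conjectured that, when $\C$ is finite, the
algebra is finitely generated and so are its modules $\Ext^\bullet_\C(\one,X)$.
This is known for finite groups~\cite{Evens}, for finite group schemes~\cite{FS}
and their Drinfeld doubles~\cite{Negron}, for small quantum groups~\cite{GK}, and
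for a number of other families; we refer to~\cite{AN} and~\cite{Bergh} for recent
accounts. The conjecture implies that $\dim\Ext^N_\C(X,Y)$ grows polynomially
with~$N$; see~\cite{BPW}. Without it, the best general bound we have found in the
literature is the exponential one that holds for every finite-dimensional algebra,
and many self-injective algebras do have exponential growth.

\medskip

We show here that this cannot happen in the presence of a tensor product. If $\C$
is any finite tensor category, $X$ and $Y$ are objects of $\C$, and
$\varepsilon>0$, then
\[
  \dim\Ext^N_\C(X,Y)\leq\exp(\varepsilon N/\log N)
  \qquad\text{for all large $N$.}
\]
This falls short of the conjecture, and of the polynomial bound that it predicts.
It does, however, need no hypothesis on $\C$ or on the field. Our main interest is
in positive characteristic, and the proof is designed for that case.

The idea is as follows. Passing to the center, we may suppose that $\C$ is braided.
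If the $e$th syzygy $X$ of $\one$ has length $d$, then the $(en)$th syzygy is a
summand of $X^{\ot n}$, an object assembled from $d^n$ words in the composition
factors of~$X$. The Hilton--Eckmann argument says that the order of the letters
does not matter in cohomology, so one hopes to count multisets instead of words.
There are two obstacles. In characteristic~$p$ we cannot average over the symmetric
group, and in any case it is only the braid group that acts on $X^{\ot n}$. Taking
homotopy orbits for the braid group gains nothing, because the homology of the pure
braid group has total dimension~$n!$. What we do instead is to start from a functor
of $n$ variables that really is symmetric, and resolve it equivariantly by tensor
product functors. The cost of this turns out to be only exponential in~$n$.

The resolution is built by the method of acyclic models~\cite{EM}, and the
complexes it produces are variants of the extended powers of
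N.~Steenrod~\cite{Steenrod}. Lemma~\ref{lem:rank} is a quantitative form of the
ghost lemma of G.~M.~Kelly~\cite{Kelly}. Playing $n!$ against an exponential is
familiar from the work of A.~Regev~\cite{Regev}.

\medskip

Section~1 contains the construction, the theorem and its proof. In Section~2 we
apply it to the usual cohomology theories of Hopf algebras and to
Auslander--Reiten theory.

\section{Definitions and the theorem}

\begin{para}
We fix an algebraically closed field $k$ and a finite tensor category $\C$ over
$k$, which we take to be strict. Our reference is~\cite{EGNO}. The tensor product
is exact in each variable, a tensor product with a projective factor is projective,
and projective objects are injective. We write $|X|$ for the Frobenius--Perron
dimension of $X$. It is additive on exact sequences, multiplicative, and not
smaller than the length of~$X$.

Let $S$ be the direct sum of the simple objects, one from each isomorphism class.
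Choose $\ell\geq1$ such that all objects have Loewy length at most $\ell$, and
$c\geq2$ such that $|P|\leq c$ for all indecomposable projectives $P$. Complexes
are graded homologically, and for a bounded complex $K$ we put
$\Ext^j(K,S)=\hom_{\mathsf D^b(\C)}(K,S[j])$.
\end{para}

\begin{para}\label{p:crude}
The $j$th term of the minimal projective resolution of $X$ has $\dim\Ext^j(X,S)$
indecomposable summands. The projective cover of $X$ has dimension at most $c|X|$,
and therefore
\begin{equation}\label{eq:crude}
  \dim\Ext^j(X,S)\leq c^j|X|.
\end{equation}
Let $P_\bullet\to\one$ be the minimal projective resolution of the unit, let
$\Omega^j$ be the image of $P_j\to P_{j-1}$, and put
\[
  b_j=\dim\Ext^j(\one,S),\qquad d_j=\operatorname{length}\Omega^j.
\]
As $\Omega^j$ is a quotient of $P_j$ and $\Omega^{j+1}$ is a subobject of it, we
have
\begin{equation}\label{eq:bd}
  d_j\leq c^j,\qquad d_j\leq c\,b_j,\qquad b_{j+1}\leq c\,b_j.
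\end{equation}
\end{para}

\begin{para}\label{p:module}
Let $\M$ be an exact module category over $\C$, so that $P\ot X$ is projective
whenever $P\in\C$ is projective and $X\in\M$. Then $P_\bullet\ot X$ is a projective
resolution of $X$. Since $P_j$ is a sum of $b_j$ objects from a finite list,
$\dim\Ext^j_\M(X,Y)=O(b_j)$ for all $X$, $Y\in\M$.

The center $\Z(\C)$ is a braided finite tensor category. The forgetful functor
$\Z(\C)\to\C$ is surjective, hence preserves projectives; see~\cite{EGNO},
section~7.13 and Theorem~6.1.16. Thus $\C$ is an exact module category over
$\Z(\C)$, and to bound the extension groups of $\C$ it is enough to bound the
numbers $b_j$ of its center.
\end{para}

\begin{para}\label{p:functors}
From here to~\ref{p:Phi} we suppose that $\C$ is braided and we fix $n\geq1$. Let
$\F$ be the category of functors $\C^n\to\C$ that are $k$-linear in each variable.
The symmetric group $\Sy_n$ acts on it by
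\[
  (\sigma F)(X_1,\dots,X_n)=F(X_{\sigma(1)},\dots,X_{\sigma(n)}).
\]
For a subgroup $G\subseteq\Sy_n$, let $\F^G$ be the category of equivariant
functors, that is, of functors $F\in\F$ endowed with isomorphisms
$\phi_\sigma:\sigma F\to F$, for $\sigma\in G$, such that
$\phi_{\tau\sigma}=\phi_\tau\circ\tau\phi_\sigma$. The forgetful functor
$\F^G\to\F$ has the left adjoint $\Ind_GF=\bigoplus_{\sigma\in G}\sigma F$.

For $W\in\C$ we define $T_W\in\F$ by
\[
  T_W(X_1,\dots,X_n)=X_1\ot\cdots\ot X_n\ot W.
\]
The braiding provides isomorphisms
\begin{equation}\label{eq:braid}
  \sigma T_W\cong T_W\qquad\text{for all $\sigma\in\Sy_n$,}
\end{equation}
but these need not make $T_W$ equivariant. On the other hand, let
$u(X)=\hom(X,\one)^*\ot_k\one$ and
\[
  U(X_1,\dots,X_n)=u(X_1)\ot\cdots\ot u(X_n).
\]
The functor $U$ is an object of $\F^{\Sy_n}$, by permutation of the vector spaces
$\hom(X_i,\one)^*$. The canonical maps $X\to u(X)$ give a morphism
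$\eta:T_\one\to U$, whose value at $(\one,\dots,\one)$ is the identity of $\one$.
\end{para}

\begin{para}\label{p:res}
An object of $\F^G$ is \emph{free on $W$} if it is isomorphic to $\Ind_GT_W$. A
complex $Z$ in $\F^G$ is \emph{acyclic} if $\Nat(T_W,Z)$ is exact for all $W\in\C$.
Equivalently, $\hom_{\F^G}(Q,Z)$ is exact for all free~$Q$. A
\emph{$G$-resolution} is an acyclic complex
\[
  \cdots\to Q_1\to Q_0\to U\to0
\]
in $\F^G$ in which all the $Q_j$ are free. By the usual comparison argument, any two
$G$-resolutions are homotopy equivalent in $\F^G$.

It follows from~\eqref{eq:braid} that the action of $\Sy_n$ on $\F$ preserves
acyclic complexes, and hence that $\Ind_G$ does. It also follows that the
restriction to $G$ of a free object of $\F^{\Sy_n}$ is free, since it is a sum of
objects of the form $\Ind_G\sigma T_W$. In particular, \emph{an $\Sy_n$-resolution
restricts to a $G$-resolution.}
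\end{para}

\begin{para}
Let $X^\vee$ be the dual of $X$ for which
$\hom(X\ot V,V')\cong\hom(V,X^\vee\ot V')$. The end
\[
  A=\int_{X\in\C}X^\vee\ot X
\]
exists because $\C$ is finite. It is dual to Lyubashenko's coend, for which
see~\cite{Shimizu}, section~2. We put $\kappa=4|A|$.
\end{para}

\begin{lemma}\label{lem:bar}
For the trivial group there is a resolution $B\to U$ with $B_0=T_\one$,
augmentation $\eta$, and $B_j$ free on an object of dimension at most
$2^{n+j}|A|^j$.
\end{lemma}

\begin{proof}
For a linear functor $Z:\C\to\C$ put $E(Z)=\int_XX^\vee\ot Z(X)$ if this end
exists. It does exactly when $W\mapsto\Nat(-\ot W,Z)$ is representable, and then it
is the representing object. Tensoring with an object preserves limits, so
$E(-\ot V)=A\ot V$. By Yoneda's lemma
\[
  \Nat(-\ot W,u)\cong\Nat\bigl(\hom(-,\one),\hom(-\ot W,\one)\bigr)
  \cong\hom(W,\one),
\]
so $E(u)=\one$.

The functor $W\mapsto-\ot W$ is left adjoint to $E$. Let $\beta\to u$ be the bar
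resolution attached to this adjunction. Its terms are $\beta_j=-\ot A^{\ot j}$, and
$E(\beta)\to E(u)=\one$ is a homotopy equivalence of complexes; see~\cite{Weibel},
section~8.6.

Suppose that each of $Z_1,\dots,Z_n$ is either $u$ or one of the $\beta_j$, and let
$Z(X_1,\dots,X_n)=Z_1(X_1)\ot\cdots\ot Z_n(X_n)$. Then
\begin{align*}
  \Nat(T_W,Z)
  &\cong\int_{X_1,\dots,X_n}
     \hom\bigl(W,X_n^\vee\ot\cdots\ot X_1^\vee\ot Z_1(X_1)\ot\cdots\ot Z_n(X_n)\bigr)\\
  &\cong\hom\bigl(W,E(Z_1)\ot\cdots\ot E(Z_n)\bigr).
\end{align*}
In the second step we used a fixed braid to bring each $X_i^\vee$ next to
$Z_i(X_i)$, and then took the ends one at a time. Both isomorphisms are natural in
the~$Z_i$.

Now let $B(X_1,\dots,X_n)=\beta(X_1)\ot\cdots\ot\beta(X_n)$. The map
$\Nat(T_W,B)\to\Nat(T_W,U)$ is obtained by applying $\hom(W,-)$ to the homotopy
equivalence $E(\beta)^{\ot n}\to\one$, so $B\to U$ is acyclic. Using the braiding,
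we see that $B_j$ is free on a sum of $\binom{n+j-1}{j}$ copies of $A^{\ot j}$.
\end{proof}

\begin{lemma}\label{lem:young}
Let $G=\Sy_{n_1}\times\cdots\times\Sy_{n_r}\subseteq\Sy_n$ be a Young subgroup.
There is a $G$-resolution $Q$ with $Q_0=\Ind_GT_\one$, augmentation induced by
$\eta$, and $Q_t$ free on an object $W_t$ with $|W_t|\leq\kappa^{n+t}$.
\end{lemma}

\begin{proof}
We use two known facts. The first is due to C.~De~Concini and
M.~Salvetti~\cite{DS}. The trivial module of a finite Coxeter group has a free
resolution with a basis in degree $a$ indexed by the descending chains
$\Gamma_1\supseteq\Gamma_2\supseteq\cdots$ of sets of Coxeter generators whose
cardinalities add up to~$a$. Such chains correspond to multisets of $a$ generators.
So $k$ has a free $kG$-resolution $L$ with $L_0=kG$ and $L_a$ of rank
$f_a\leq2^{n+a}$.

The second goes back to C.~T.~C.~Wall~\cite{Wall}. Suppose that
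$\cdots\to M_1\to M_0\to M\to0$ is an exact sequence in an abelian category and
that $R_{a,\bullet}\to M_a$ are projective resolutions. Then $M$ has a projective
resolution with terms $\bigoplus_{a+j=t}R_{a,j}$ and augmentation
$R_{0,0}\to M_0\to M$. It is obtained by resolving the complexes
$M_a\to\cdots\to M_0$ inductively, as mapping cones.

The complex $L\ot_kU\to U$, with the diagonal equivariant structure, is
contractible in $\F$ and hence acyclic, and $L_a\ot_kU$ is a sum of $f_a$ copies of
$\Ind_GU$. The complex $\Ind_GB\to\Ind_GU$ is acyclic by~\ref{p:res}
and~\ref{lem:bar}. Consider the functor $Z\mapsto\hom_{\F^G}(-,Z)$ from $\F^G$ to
the abelian category of contravariant linear functors from free objects to vector
spaces. It turns acyclic complexes into exact ones and free objects into
projectives, and it is bijective on morphisms with free source. Wall's construction
therefore yields a $G$-resolution with
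\[
  Q_t=\bigoplus_{a+j=t}(\Ind_GB_j)^{\oplus f_a}.
\]
This is free on an object of dimension at most
$(t+1)\,2^{2n+t}|A|^t\leq\kappa^{n+t}$.
\end{proof}

\begin{para}\label{p:Phi}
Let $F\in\F^G$, and let $\mathbf X=(X_1,\dots,X_n)$ be such that
$X_{\sigma(i)}=X_i$ for all $\sigma\in G$. Then $G$ acts on $F(\mathbf X)$, and we
write $F(\mathbf X)_G$ for the coinvariants. This is an additive functor of $F$.
If $F=\Ind_GT_W$, the group permutes the summands freely, so
\begin{equation}\label{eq:coinv}
  F(\mathbf X)_G\cong X_1\ot\cdots\ot X_n\ot W.
\end{equation}
The same applies when the $X_i$ are bounded complexes, provided we take total
complexes and let $G$ act with the Koszul signs.

Fix an $\Sy_n$-resolution $Q$ as in~\ref{lem:young}, and let $Q_{\leq t}$ be the
subcomplex $Q_t\to\cdots\to Q_0$. For a bounded complex $K$ we let $\Phi_t(K)$ be
the total complex of
\[
  Q_{\leq t}(K,\dots,K)_{\Sy_n}.
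\]
We obtain a chain of complexes
\[
  K^{\ot n}=\Phi_0(K)\subseteq\Phi_1(K)\subseteq\Phi_2(K)\subseteq\cdots,
\]
natural in $K$, with $\Phi_t(K)/\Phi_{t-1}(K)\cong(K^{\ot n}\ot W_t)[t]$. The group
$\Sy_n$ acts trivially on $U(\one,\dots,\one)=\one$. The augmentation therefore
gives a morphism of complexes $\Phi_t(\one)\to\one$, and this is a retraction of
the inclusion $\one=\Phi_0(\one)\subseteq\Phi_t(\one)$.
\end{para}

\begin{lemma}\label{lem:rank}
Let $K_0\to K_1\to\cdots\to K_m$ be filtration-preserving morphisms of bounded
complexes, each endowed with a decreasing filtration with $m$ layers
$\gr^0,\dots,\gr^{m-1}$. Let $h=\Ext^i(-,S)$ for some $i$, and suppose that
\[
  \rk\bigl(h(\gr^sK_{t+1})\to h(\gr^sK_t)\bigr)\leq r_s
\]
for all $s$ and all $t<m$. Then $h(K_m)\to h(K_0)$ has rank at most
$r_0+\cdots+r_{m-1}$.
\end{lemma}

\begin{proof}
We use induction on $m$; for $m=0$ the complex is zero. Let $K'_t$ be the kernel of
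$K_t\to\gr^0K_t$, and let $V\subseteq h(K_m)$ be the subspace of classes whose
image in $h(K'_1)$ vanishes. By induction, applied to $K'_1\to\cdots\to K'_m$, the
codimension of $V$ is at most $r_1+\cdots+r_{m-1}$. The image of $V$ in $h(K_1)$
comes from $h(\gr^0K_1)$. Its image in $h(K_0)$ thus lies in that of the
composition $h(\gr^0K_1)\to h(\gr^0K_0)\to h(K_0)$, which has dimension at
most~$r_0$.
\end{proof}

\begin{theorem}\label{thm}
Let $\C$ be a finite tensor category over an algebraically closed field of any
characteristic.
\begin{enumerate}
\item[\textup{(i)}] If $\C$ is braided, there is a constant $\gamma$ such that
\[
  b_{(e+\ell)n+1}\leq\gamma^n\binom{n+d_e-1}{n}
\]
for all $n\geq1$ and all even $e\geq2$.
\item[\textup{(ii)}] In general, for all $X$, $Y\in\C$ and all $\varepsilon>0$ we
have $\dim\Ext^N_\C(X,Y)\leq\exp(\varepsilon N/\log N)$ for all sufficiently
large~$N$.
\end{enumerate}
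\end{theorem}

\begin{proof}
(i) Put $m=n\ell$, $N=en+m+1$, $X=\Omega^e$, $d=d_e$ and $h=\Ext^{m+1}(-,S)$. We
show first that
\begin{equation}\label{eq:lower}
  b_N\leq\rk\bigl(h(\Phi_m(X))\to h(\Phi_0(X))\bigr).
\end{equation}
Let $K$ be the complex $X\to P_{e-1}\to\cdots\to P_0$, with $X$ in degree $e$. It
comes with a quasi-isomorphism $K\to\one$ and a projection $K\to X[e]$. As $\ot$ is
exact, $K^{\ot n}\to\one$ is a quasi-isomorphism, and by~\ref{p:Phi} so is
$\Phi_t(K)\to\Phi_t(\one)$ for all $t$.

Since $e$ is even, $\Phi_t(X[e])=\Phi_t(X)[en]$. The map
$\Phi_t(K)\to\Phi_t(X)[en]$ is surjective. Its kernel is concentrated in degrees
less than $en+t$, and it consists of projectives, because each of its terms is a
sum of tensor products with some $P_j$ as a factor. For $t\leq m$ both
$\Ext^{N-1}(-,S)$ and $\Ext^N(-,S)$ vanish on this kernel. We get isomorphisms
\[
  \Ext^N(\Phi_t(\one),S)\cong\Ext^N(\Phi_t(K),S)\cong h(\Phi_t(X)),
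  \qquad 0\leq t\leq m,
\]
compatible with the inclusions. The retraction of~\ref{p:Phi} shows that
\[
  \Ext^N(\Phi_m(\one),S)\to\Ext^N(\Phi_0(\one),S)=\Ext^N(\one,S)
\]
is surjective, and~\eqref{eq:lower} follows.

We now bound this rank from above. Let
$X=X^0\supseteq X^1\supseteq\cdots\supseteq X^\ell=0$ be the radical series. If
$F\in\F$ is exact in each variable, as the $Q_j$ are, we filter $F(X,\dots,X)$ by
taking as $s$th step the sum of the subobjects $F(X^{i_1},\dots,X^{i_n})$ with
$i_1+\cdots+i_n\geq s$. The filtration is natural in $F$ and invariant under
permutation of the variables, and the associated graded object is
$F(\gr X,\dots,\gr X)$. For free $F$ all this passes to coinvariants,
by~\eqref{eq:coinv}. Thus the complexes $\Phi_t(X)$ are compatibly filtered, with
$n(\ell-1)+1\leq m$ layers, and $\gr\Phi_t(X)=\Phi_t(\gr X)$. We add zero layers so
as to have exactly $m$.

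Write $\gr X=S_1\oplus\cdots\oplus S_d$, with each $S_i$ simple and contained in
one layer. For $\alpha\in\{1,\dots,d\}^n$ let
$\mathbf S_\alpha=(S_{\alpha_1},\dots,S_{\alpha_n})$ and let
$G_\alpha\subseteq\Sy_n$ be the stabilizer of $\alpha$. Expanding by multilinearity
and grouping the summands into orbits, we find
\begin{equation}\label{eq:orbits}
  \gr\Phi_t(X)=\bigoplus_{\alpha_1\leq\cdots\leq\alpha_n}
     Q_{\leq t}(\mathbf S_\alpha)_{G_\alpha}.
\end{equation}
There are $\binom{n+d-1}{n}$ summands. Each lies in a single layer, and the
decomposition is compatible with the inclusions.

Fix a weakly increasing $\alpha$, so that $G=G_\alpha$ is a Young subgroup. Let
$Q'$ be the $G$-resolution given by~\ref{lem:young}, with $Q'_j$ free on $W'_j$.
By~\ref{p:res} there are morphisms $f:Q\to Q'$ and $g:Q'\to Q$ of complexes in
$\F^G$ such that $gf$ is homotopic to the identity. The homotopy maps $Q_{\leq t}$
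into $Q_{\leq t+1}$, so the inclusion $Q_{\leq t}\to Q_{\leq t+1}$ is homotopic to
a morphism that factors through $Q'_{\leq t}$. This remains true after applying the
additive functor $F\mapsto F(\mathbf S_\alpha)_G$. For $t<m$, the map
\[
  h\bigl(Q_{\leq t+1}(\mathbf S_\alpha)_G\bigr)\to
  h\bigl(Q_{\leq t}(\mathbf S_\alpha)_G\bigr)
\]
therefore has rank at most $\dim h(Q'_{\leq t}(\mathbf S_\alpha)_G)$.
By~\eqref{eq:coinv} and~\eqref{eq:crude}, and because $|S_i|\leq c$, this is at
most
\[
  \sum_{j=0}^t\dim\Ext^{m+1-j}(S_{\alpha_1}\ot\cdots\ot S_{\alpha_n}\ot W'_j,S)
  \leq m\,c^{m+1}c^n\kappa^{n+m}\leq\gamma^n,
\]
where $\gamma=2^\ell c^{\ell+2}\kappa^{\ell+1}$.

We can now apply Lemma~\ref{lem:rank} to $\Phi_0(X)\to\cdots\to\Phi_m(X)$, taking
for $r_s$ the product of $\gamma^n$ and the number of summands
of~\eqref{eq:orbits} in the $s$th layer. Together with~\eqref{eq:lower}, it
gives~(i).

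\smallskip

(ii) By~\ref{p:module} we may suppose that $\C$ is braided, and need only bound
$b_N$. Put $\lambda_N=\log\max(b_N,1)$. Let $e\geq2$ be even and $N>e+\ell$, and
write $N=(e+\ell)n+1+r$ with $0\leq r<e+\ell$. From~(i) and~\eqref{eq:bd} we get
$b_N\leq c^{e+\ell}\gamma^n2^{n+d_e}$, so that
\begin{equation}\label{eq:main}
  \lambda_N\leq\frac Ne\log(2\gamma)+d_e\log2+(e+\ell)\log c.
\end{equation}
Take for $e$ the largest even integer with $c^e\leq\sqrt N$. Then
$d_e\leq\sqrt N$ by~\eqref{eq:bd}, and~\eqref{eq:main} shows that
$\lambda_N=O(N/\log N)$.

In particular $d_e\leq c\,b_e\leq\exp(o(e))$. Given any $a>0$, we may then take for
$e$ the least even integer above $a\log N$ and still have $d_e\leq\sqrt N$ for
large~$N$. Now~\eqref{eq:main} gives
\[
  \limsup_{N\to\infty}\frac{\lambda_N\log N}{N}\leq\frac{\log(2\gamma)}a.
\]
As $a$ is arbitrary, $\lambda_N=o(N/\log N)$.
\end{proof}

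\section{Applications}

\begin{para}
Let us say that a graded vector space has \emph{slow growth} if the dimensions of
its components satisfy the bound in~\ref{thm}(ii). Its Poincar\'e series then
converges in the open unit disc.

If $H$ is a finite-dimensional Hopf algebra or quasi-Hopf algebra, over any field,
then $\Ext_H^\bullet(X,Y)$ has slow growth for all finite-dimensional modules $X$
and $Y$. Indeed, dimensions are unchanged when we extend scalars to the algebraic
closure, and there the modules form a finite tensor category.
\end{para}

\begin{para}
Let $R$ be a finite-dimensional Hopf algebra in the category of Yetter--Drinfeld
modules over a finite-dimensional Hopf algebra $H$, for instance a
finite-dimensional Nichols algebra over a finite group. The bosonization $R\#H$ is
free over $R$. By Shapiro's lemma, $\Ext^\bullet_R(k,k)$ is the cohomology of
$R\#H$ with values in a finite-dimensional module, so it has slow growth.

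By~\ref{p:module}, applied to the action of the center, the extension groups of
any exact module category over a finite tensor category have slow growth as well.
\end{para}

\begin{para}
The theorem also covers the other theories treated in~\cite{SA}. If $H$ is a
finite-dimensional Hopf algebra, then so is $H\ot H^{\mathrm{op}}$. The Hochschild
cohomology of $H$ with values in any finite-dimensional bimodule therefore has slow
growth, and passing to $H^*$ we obtain the same for Cartier cohomology.

The Gerstenhaber--Schack cohomology of $H$ is the algebra of self-extensions of $H$
as a Hopf bimodule~\cite{Taillefer}, and Hopf bimodules are equivalent to modules
over the Drinfeld double~\cite{Schauenburg}. This cohomology too has slow growth.
\end{para}

\begin{para}
P.~Webb~\cite{Webb} proved that the tree class of a component of the stable
Auslander--Reiten quiver of a finite group algebra is a finite Dynkin, infinite
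Dynkin or Euclidean diagram. His proof rests on the finite generation of
cohomology. For self-injective algebras, the link between the shape of a component
and the growth of resolutions has been studied by Y.~Zhang~\cite{Zhang} and by
O.~Kerner and D.~Zacharia~\cite{KZ}. Slow growth is enough to conclude:

\emph{In any finite tensor category, every component $\Theta$ of the stable
Auslander--Reiten quiver has as tree class a finite Dynkin, infinite Dynkin or
Euclidean diagram.}

To see this, put $p_X(x)=\sum_j\dim\Ext^j(X,S)\,x^j$. By the theorem, this series
converges for $0<x<1$. If $X$ is not projective, it has infinite projective
dimension, so all the coefficients are positive and $p_X(x)\to\infty$ as $x\to1$.
The Auslander--Reiten translate is $\tau=\Omega^2\nu$, where $\Omega$ is the syzygy
operator and the Nakayama functor $\nu$ is an autoequivalence. For $X\in\Theta$,
then, $x^2p_{\tau X}(x)$ differs from $p_X(x)$ by a polynomial, and
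$p_{\tau X}/p_X\to1$ as $x\to1$.

The almost split sequence $0\to\tau X\to Y\to X\to0$ gives
$p_Y\leq p_{\tau X}+p_X$. An arrow $X'\to X$ of $\Theta$ is accompanied by an arrow
$\tau X\to X'$, so both $p_{X'}/p_X$ and $p_X/p_{X'}$ stay bounded as $x\to1$. Fix
$X_0\in\Theta$, and let $\delta(X)$ be the limit of $p_X/p_{X_0}$ along a fixed
ultrafilter on $(0,1)$ converging to~$1$. Since $\Theta$ is connected,
$0<\delta(X)<\infty$ for all $X\in\Theta$. Moreover
\[
  \delta(\tau X)=\delta(X),\qquad 2\delta(X)\geq\sum\delta(X'),
\]
where the sum runs over the non-projective indecomposable summands $X'$ of $Y$,
with their multiplicities.

So $\delta$ induces a positive subadditive function on the tree of $\Theta$. By a
theorem of D.~Happel, U.~Preiser and C.~M.~Ringel~\cite{HPR}, see
also~\cite{Benson}, section~4.5, a connected valued graph that carries such a
function is one of the diagrams listed. That theorem is usually stated for integral
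functions. The part we need is proved by pairing the function with the positive
null vector of a Euclidean subdiagram, and this works equally well for real ones.
\end{para}

\begin{para}
The binomial coefficient in~\ref{thm}(i) is a polynomial in $n$ for fixed $e$, as
the conjecture of Etingof and Ostrik would lead one to expect. What keeps us from
polynomial growth is the factor $\gamma^n$. It does not depend on $e$, which is why
the argument succeeds, but we do not know how to remove it.
\end{para}

\begin{thebibliography}{99}

\bibitem{AN} N.~Andruskiewitsch, S.~Natale, \emph{On the finite generation of the
cohomology of abelian extensions of Hopf algebras}, arXiv:2407.05881.

\bibitem{Benson} D.~J.~Benson, \emph{Representations and cohomology I}, Cambridge
University Press, 1991.

\bibitem{Bergh} P.~A.~Bergh, \emph{On the cohomology of finite tensor categories},
arXiv:2604.20491.

\bibitem{BPW} P.~A.~Bergh, J.~Y.~Plavnik, S.~Witherspoon, \emph{Support varieties
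for finite tensor categories: complexity, realization, and connectedness}, J.~Pure
Appl. Algebra 225 (2021).

\bibitem{DS} C.~De~Concini, M.~Salvetti, \emph{Cohomology of Coxeter groups and
Artin groups}, Math. Res. Lett. 7 (2000), 213--232.

\bibitem{EH} B.~Eckmann, P.~J.~Hilton, \emph{Group-like structures in general
categories I}, Math. Ann. 145 (1962), 227--255.

\bibitem{EM} S.~Eilenberg, S.~Mac~Lane, \emph{Acyclic models}, Amer. J.~Math. 75
(1953), 189--199.

\bibitem{EGNO} P.~Etingof, S.~Gelaki, D.~Nikshych, V.~Ostrik, \emph{Tensor
categories}, American Mathematical Society, 2015.

\bibitem{EO} P.~Etingof, V.~Ostrik, \emph{Finite tensor categories}, Mosc. Math.
J.~4 (2004), 627--654.

\bibitem{Evens} L.~Evens, \emph{The cohomology ring of a finite group}, Trans.
Amer. Math. Soc. 101 (1961), 224--239.

\bibitem{FS} E.~M.~Friedlander, A.~Suslin, \emph{Cohomology of finite group schemes
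over a field}, Invent. Math. 127 (1997), 209--270.

\bibitem{GK} V.~Ginzburg, S.~Kumar, \emph{Cohomology of quantum groups at roots of
unity}, Duke Math. J.~69 (1993), 179--198.

\bibitem{HPR} D.~Happel, U.~Preiser, C.~M.~Ringel, \emph{Vinberg's characterization
of Dynkin diagrams using subadditive functions with application to DTr-periodic
modules}, Lecture Notes in Math. 832, Springer, 1980, 280--294.

\bibitem{Kelly} G.~M.~Kelly, \emph{Chain maps inducing zero homology maps}, Proc.
Cambridge Philos. Soc. 61 (1965), 847--854.

\bibitem{KZ} O.~Kerner, D.~Zacharia, \emph{Auslander--Reiten theory for modules of
finite complexity over self-injective algebras}, Bull. London Math. Soc. 43 (2011).

\bibitem{Negron} C.~Negron, \emph{Finite generation of cohomology for Drinfeld
doubles of finite group schemes}, arXiv:2005.14106.

\bibitem{Regev} A.~Regev, \emph{Existence of identities in $A\ot B$}, Israel
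J.~Math. 11 (1972), 131--152.

\bibitem{Schauenburg} P.~Schauenburg, \emph{Hopf modules and Yetter--Drinfel'd
modules}, J.~Algebra 169 (1994), 874--890.

\bibitem{Shimizu} K.~Shimizu, \emph{Non-degeneracy conditions for braided finite
tensor categories}, arXiv:1602.06534.

\bibitem{Steenrod} N.~E.~Steenrod, \emph{Homology groups of symmetric groups and
reduced power operations}, Proc. Nat. Acad. Sci. U.S.A. 39 (1953), 213--217.

\bibitem{SA} M.~Su\'arez-\'Alvarez, \emph{The Hilton--Eckmann argument for the
anti-commutativity of cup products}, Proc. Amer. Math. Soc. 132 (2004), 2241--2246.

\bibitem{Taillefer} R.~Taillefer, \emph{Cohomology theories of Hopf bimodules and
cup-product}, Algebr. Represent. Theory 7 (2004), 471--490.

\bibitem{Wall} C.~T.~C.~Wall, \emph{Resolutions for extensions of groups}, Proc.
Cambridge Philos. Soc. 57 (1961), 251--255.

\bibitem{Webb} P.~J.~Webb, \emph{The Auslander--Reiten quiver of a finite group},
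Math. Z.~179 (1982), 97--121.

\bibitem{Weibel} C.~A.~Weibel, \emph{An introduction to homological algebra},
Cambridge University Press, 1994.

\bibitem{Zhang} Y.~Zhang, \emph{Eigenvalues of Coxeter transformations and the
structure of regular components of an Auslander--Reiten quiver}, Comm. Algebra 17
(1989).

\end{thebibliography}

\end{document}
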